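\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ev}{ev}

\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Newton polyhedra and oscillatory integral operators]{The Newton polyhedron and oscillatory integral operators in any number of variables}
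\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove an operator version of Varchenko's theorem. In all dimensions and for every Newton polyhedron, the $L^2$ decay rate of an oscillatory integral operator whose smooth phase has generic Taylor coefficients is exactly $1/(2\delta)$, where $\delta$ is the Newton distance. The genericity condition is explicit: the coefficients on one face are multiplied by certain sines, and the resulting polynomial must be nondegenerate in the sense of Kouchnirenko. Without the sines the statement is false. The upper bound carries a loss of $\lambda^\epsilon$ and is stable under smooth perturbations of the phase. It is proved by studying a twisted trace of $T_\lambda^*T_\lambda$ in characteristic $p$, and returning to real integrals by means of Hodge ideals.
\end{abstract}

\maketitle

\section{Introduction}

To a smooth real function $S$, defined near the origin of $\R^{n_X}\times\R^{n_Z}$, and an amplitude $a\in C_0^\infty$, we associate the operators
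\begin{equation}\label{def}
T_\lambda u(x)=T_\lambda[S,a]u(x)=\int_{\R^{n_Z}}e^{i\lambda S(x,z)}a(x,z)u(z)\,dz,\qquad \lambda\ge 1,
\end{equation}
from $L^2(\R^{n_Z})$ to $L^2(\R^{n_X})$. The \emph{decay rate} $r(S)$ is the supremum of the numbers $r$ for which there is a neighborhood $U$ of the origin with $\|T_\lambda\|=O(\lambda^{-r})$ for all $a\in C_0^\infty(U)$. If $S''_{xz}(0)$ has full rank, then $r(S)=\frac12\min(n_X,n_Z)$ by H\"ormander's theorem \cite{hor}. The problem is to find $r(S)$ when the rank drops.

Write $N=n_X+n_Z$, $y=(x,z)$ and $\one=(1,\dots,1)$, and let $\sum c_\mu y^\mu$ be the Taylor series of $S$. An exponent $\mu=(\alpha,\beta)$ is \emph{mixed} if $\alpha\ne0$ and $\beta\ne 0$. The other terms are called \emph{pure}, and they have no effect on the norm. We always assume that some mixed coefficient is nonzero. The \emph{Newton polyhedron} and the \emph{Newton distance} of $S$ are
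\[
\cN(S)=\text{convex hull}\Bigl(\bigcup_{\mu\text{ mixed},\ c_\mu\ne0}(\mu+\R_+^N)\Bigr),\qquad
\delta(S)=\min\{t: t\one\in\cN(S)\}.
\]
Testing $T_\lambda$ on boxes gives $r(S)\le 1/(2\delta(S))$. Two classical results suggest that equality should be typical. The first concerns scalar integrals, for which the polyhedron is formed from all Taylor terms \cite{var}, \cite[Ch.~6]{agv}.

\begin{theorema}[Varchenko]
Let $f$ be real analytic near $0\in\R^N$, vanishing there to order at least two, with Newton distance $\delta$. Suppose that for every compact face of its Newton polyhedron, the sum of the terms on that face has no critical point in $(\R\setminus0)^N$. Then, for amplitudes of small support,
\[
\Bigl|\int e^{i\lambda f}a\,dy\Bigr|\le C\lambda^{-1/\delta}(\log\lambda)^{N-1},\qquad\lambda\ge2.
\]
\end{theorema}

The second is the main result of \cite{ps97}, later extended to smooth phases by Rychkov \cite{rychkov} and Greenblatt \cite{greenblatt}.

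\begin{theoremb}[Phong and Stein]
If $n_X=n_Z=1$ and $S$ is real analytic, then $\|T_\lambda\|\le C\lambda^{-1/(2\delta(S))}$ for amplitudes of small support.
\end{theoremb}

In more variables, sharp results have been available only for special classes of phases. For $n_X,n_Z\ge2$, Greenleaf, Pramanik and Tang \cite{gpt} found the decay rate for generic homogeneous polynomials of degree $m\ge N$, and for generic cubics in $(2+2)$--dimensions. They compared these rates with $1/(2\delta)$, raised the question of how decay and Newton distance are related in general, and conjectured an answer for homogeneous phases (see \S\ref{modified}). In $(2+1)$--dimensions, classes of homogeneous phases are treated in \cite{tang,lt,cly}, and phases of the form $P(x)z^k$ in \cite{xu}. For $L^p$ estimates with homogeneous phases, see \cite{xy,hs}. Newton polyhedra of any dimension appear in \cite{pss,ggx}, but for multilinear forms in functions of one variable each.

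The difficulty can be seen as follows. In Theorem A, generic coefficients make the phase nonstationary on each dyadic box. For operators, the degeneracies of $S''_{xz}$ on these boxes cannot be removed by varying the coefficients. For instance, the mixed Hessian of $\sum_i(c_ix_i^2z_i+c_i'x_iz_i^2)$ vanishes entirely at points where no coordinate is zero, for all nonzero $c_i,c_i'$. Already for cubics in $(2+2)$--dimensions, the analysis near the zeros of $\det S''_{xz}$ occupies much of \cite{gpt}.

In this paper we show that the Newton distance gives the generic decay rate for every polyhedron, in all dimensions. To state the genericity condition we need some terminology. A compact face $F$ of $\cN(S)$ is \emph{principal} if it contains a point all of whose coordinates are at most $\delta(S)$. A \emph{weight} for $F$ is a vector $w=(w',w'')\in(0,\infty)^{n_X}\times(0,\infty)^{n_Z}$ such that $w\cdot\mu\ge1$ on $\cN(S)$, with equality exactly on $F$. A principal face with a weight always exists (Lemma \ref{face}). For a power series $g$, we write $g_F$ for the sum of its terms with exponents in $F$.

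\begin{defn}
Let $P=\sum c_{\alpha\beta}x^\alpha z^\beta$ be a polynomial whose exponents satisfy $w'\cdot\alpha+w''\cdot\beta=1$. The \emph{twist} of $P$ is
\begin{equation}\label{twist}
P^\sharp(x,z)=\sum \sin(\pi\, w''\cdot\beta)\,c_{\alpha\beta}\,x^\alpha z^\beta .
\end{equation}
A polynomial $g$ whose exponents have convex hull $F$ is \emph{nondegenerate} if, for every face $F'$ of $F$, including $F$ itself, $g_{F'}$ has no critical point in $(\C\setminus0)^N$.
\end{defn}

The second notion is that of Kouchnirenko \cite{kou}. The sine in (\ref{twist}) vanishes on pure terms and is positive on mixed ones. Our main result is the following.

\begin{thm}\label{thm1}
Let $S$ be smooth, with Newton distance $\delta$. Suppose that $(S_F)^\sharp$ is nondegenerate for some principal face $F$ and some weight for $F$. Then
\[
r(S)=\frac1{2\delta}.
\]
Moreover, for every $\epsilon>0$ there are a neighborhood $U$ of the origin and positive constants $M,\eta,C$ such that
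\begin{equation}\label{mainest}
\|T_\lambda[\widetilde S,a]\|\le C\|a\|_{C^{N+1}}\,\lambda^{-\frac1{2\delta}+\epsilon},\qquad\lambda\ge1,
\end{equation}
for all $a\in C_0^\infty(U)$ and all smooth real $\widetilde S$ with $\|\widetilde S-S\|_{C^M(U)}\le\eta$.
\end{thm}

The hypothesis is generic, whichever monomials are allowed to occur in $S$.

\begin{thm}\label{thm2}
Let $A$ be any nonempty set of mixed exponents, and let $\delta$ be the Newton distance of the convex hull of $A+\R^N_+$. There is a nonzero polynomial $H$ in finitely many of the variables $c_\mu$, $\mu\in A$, with the following property. If the mixed Taylor exponents of a smooth phase $S$ lie in $A$, and its coefficients satisfy $H(c)\ne0$, then Theorem \ref{thm1} applies to $S$ and $r(S)=1/(2\delta)$.
\end{thm}

For homogeneous phases the method also gives a bound that needs no hypothesis and is independent of the linear coordinates in $x$ and in $z$.

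\begin{thm}\label{thm3}
Let $S=\sum_{j=1}^{m-1}S_j$ be a homogeneous polynomial of degree $m$, where $S_j$ is homogeneous of degree $j$ in $z$. Let $q$ be the codimension in $\C^N$ of the critical set of $S^\sharp=\sum_j\sin(\pi j/m)S_j$. Then, for every amplitude and every $\epsilon>0$,
\[
\|T_\lambda\|\le C\lambda^{-\frac q{2m}+\epsilon}.
\]
In particular, if the origin is the only critical point of $S^\sharp$, then $r(S)=N/(2m)$.
\end{thm}

\noindent\emph{Remarks.}
\begin{enumerate}
\item If the exponents occurring in $S_F$ are linearly independent, the hypothesis of Theorem \ref{thm1} holds for all nonzero values of the coefficients. No condition is ever imposed on the terms off $F$.
\item The twist cannot be omitted. In \S\ref{assumptions} we give a phase which is itself nondegenerate, but has $r(S)<1/(2\delta)$.
\item For cubics, $S^\sharp=\frac{\sqrt3}2S$. Thus in $(2+2)$--dimensions $r(S)=2/3$ whenever the complex cubic surface $\{S=0\}$ is nonsingular.
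\item The exponent in Theorem \ref{thm1} is exact, but we do not prove an endpoint or logarithmic estimate. In this respect Theorem B and the results of \cite{gpt} are more precise where they apply. Also, $U$ may depend on $\epsilon$. If $S$ is homogeneous with respect to some positive weights, a dilation shows that the bound $O(\lambda^{-1/(2\delta)+\epsilon})$ holds for every amplitude.
\end{enumerate}

The proof makes no decomposition along the zeros of the Hessian. Let $P=S_F$. We use the inequality $\|T_\lambda\|^{2k}\le\tr(T_\lambda^*T_\lambda)^k$ with $k$ large. For the phase $P$, the trace is a scalar oscillatory integral with phase
\begin{equation}\label{cycle}
\Phi_k=\sum_{i=1}^k\bigl[P(x^i,z^i)-P(x^i,z^{i+1})\bigr],\qquad z^{k+1}=z^1,
\end{equation}
where $x^i\in\R^{n_X}$ and $z^i\in\R^{n_Z}$. Theorem A does not apply to $\Phi_k$, which is critical along the whole diagonal. However, $P$ is invariant under the complex rotation $(J',J)$, where
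\begin{equation}\label{J}
J'=\operatorname{diag}(e^{2\pi iw'_l}),\qquad J=\operatorname{diag}(e^{2\pi iw''_l}).
\end{equation}
Formally, $J$ commutes with $T_\lambda^*T_\lambda$, and the trace of their product has the phase
\begin{equation}\label{twisted}
P(x,z)-P(x,Jz)=-2i\,P^\sharp(x,J^{1/2}z),\qquad J^{1/2}=\operatorname{diag}(e^{\pi iw''_l}),
\end{equation}
which is nondegenerate. This observation becomes useful in characteristic $p$. There decay is expressed by the \emph{nonvanishing} of coefficients of a truncated exponential, and an operator with nonzero trace has all of its powers nonzero. Thus the single polynomial (\ref{twisted}) controls every $\Phi_k$.

Genericity is proved in \S2 and sharpness in \S3. The argument in characteristic $p$ is given in \S4. In \S5 we reduce the theorems to an estimate for scalar integrals, which is proved in \S6.

\section{Generic phases with a given Newton polyhedron}

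\begin{lemma}\label{face}
Every Newton polyhedron $\cN$ has a principal face with a weight.
\end{lemma}

\begin{proof}
Among the points of $\cN$ with all coordinates at most $\delta$, choose $\mu^0$ with the least sum of coordinates. Let $F$ be the face containing $\mu^0$ in its relative interior. It is the set where some linear function $w\cdot\mu$, with $w\in\R_+^N$, attains its minimum on $\cN$. If $w_i=0$, then $F+\R_+e_i\subset F$, where $e_i$ is the $i$th basis vector. Hence $\mu^0-te_i\in F$ for small $t>0$, contrary to the choice of $\mu^0$. So all $w_i$ are positive. It follows that $F$ is compact and that the minimum is positive, and we normalize it to be $1$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm2}}]
Apply Lemma \ref{face} to the convex hull of $A+\R_+^N$, and let $A_0=A\cap F$. This is a finite set with convex hull $F$. If $c_\mu\ne0$ for all $\mu\in A_0$, then $\delta(S)=\delta$, and $F$ is a principal face of $\cN(S)$ with the same weight. The twist acts on $\C^{A_0}$ as an invertible diagonal map. It therefore suffices to show that the degenerate polynomials $g=\sum_{\mu\in A_0}c_\mu y^\mu$ lie in a proper algebraic subset of $\C^{A_0}$. We recall the standard argument (cf.\ \cite{kou}).

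Fix a face $F'$ of $F$, and let $d=\dim F'+1$ be the dimension of its linear span. A point $y\in(\C\setminus0)^N$ is critical for $g_{F'}$ exactly when
\[
\sum_{\mu\in A_0\cap F'}c_\mu y^\mu\,\mu=0.
\]
For fixed $y$ these are $d$ independent linear conditions on $c$. So the pairs $(c,y)$ satisfying them form a variety of dimension $|A_0|+N-d$. For fixed $c$, the set of solutions $y$ is invariant under the subgroup of $(\C\setminus 0)^N$ on which the monomials $y^\mu$, $\mu\in A_0\cap F'$, all agree. That group has dimension $N-d+1$. Hence the projection of the variety to $\C^{A_0}$ has dimension less than $|A_0|$.
\end{proof}

The displayed equation has no solution if the exponents occurring in $g$ are linearly independent. This justifies Remark (1).

\section{Sharpness and relation with the modified Newton distance}

\subsection{Optimality of the decay rate}

Subtracting $S(x,0)+S(0,z)-S(0,0)$ from the phase multiplies $T_\lambda$ on each side by a unimodular function. We may therefore assume, when convenient, that
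\begin{equation}\label{normal}
S(x,0)=S(0,z)=0.
\end{equation}
The following is the usual box example, as in \cite{ps97,gpt}.

\begin{proposition}\label{lower}
For every smooth $S$, $r(S)\le1/(2\delta(S))$.
\end{proposition}

\begin{proof}
Assume (\ref{normal}) and $a(0)\ne0$. A supporting hyperplane at $\delta\one$ provides $v\in\R_+^N$ with $v\cdot\mu\ge1$ on $\cN(S)$ and $\sum v_i=1/\delta$. For $\epsilon>0$, let $B=B_X\times B_Z$ be the box $\{|y_i|\le\lambda^{-v_i-\epsilon}\}$. Taylor's formula, with a remainder of order greater than $1/\epsilon$, shows that $\sup_B|\lambda S|\to0$ as $\lambda\to\infty$. Pairing $T_\lambda$ with the characteristic functions of $B_Z$ and $B_X$ gives, for large $\lambda$,
\[
\|T_\lambda\|\ge c|B|^{1/2}\ge c\lambda^{-\frac1{2\delta}-\frac{N\epsilon}2}.\qedhere
\]
\end{proof}

\subsection{The role of the twist}\label{assumptions}

In $(2+2)$--dimensions, put $t=x_2z_2$ and
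\[
S=(x_1+z_1+t)^2-x_1^2-z_1^2=2x_1z_1+2x_1t+2z_1t+t^2.
\]
The four exponents are the vertices of a parallelogram $F$, with weight $w'=w''=(\frac12,\frac14)$. The average of the first three is $\frac23\one$, so $F$ is principal and $1/(2\delta)=3/4$. The polynomial $S$ is nondegenerate. Indeed, it is a nonsingular quadratic form in $(x_1,z_1,t)$, and the exponents on each proper face of $F$ are linearly independent.

On the other hand, if $a\ge0$ and $a(0)>0$, then stationary phase in $x_1$ gives
\[
\|T_\lambda\|\ge c\,\Bigl|\iint e^{i\lambda(x_1+z_1+t)^2}a(x,z)\,dx\,dz\Bigr|\ge c'\lambda^{-1/2}
\]
for large $\lambda$. Thus the classical nondegeneracy condition does not imply the Newton rate for operators. The twist detects the failure, since
\[
S^\sharp=2x_1z_1+\sqrt2\,x_1t+\sqrt2\,z_1t+t^2=(\sqrt2\,x_1+t)(\sqrt2\,z_1+t)
\]
is critical wherever both factors vanish.

Our condition is nevertheless not necessary. Theorem B applies to $S=xz(x^2+\sqrt2\,xz+z^2)$, although $S^\sharp=2^{-1/2}xz(x+z)^2$ is degenerate.

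\subsection{The modified Newton distance}\label{modified}

For a homogeneous polynomial $S$, let $\delta_{mod}(S)$ be the supremum of the Newton distances of $S(L_1x,L_2z)$ over invertible linear maps $L_1,L_2$. It was conjectured in \cite[\S4.3]{gpt} that $\|T_\lambda\|\le C\lambda^{-1/(2\delta_{mod})}(\log\lambda)^l$ for some $l$.

Since $r(S)$ is invariant under these maps, Proposition \ref{lower} shows that $\delta_{mod}(S)=\delta(S)$ whenever Theorem \ref{thm1} applies. So the conjecture holds, with $\lambda^\epsilon$ in place of the logarithm, for generic linear combinations of any prescribed monomials of degree $m$.

Some genericity is needed. Take $S=(x\cdot z)^2$ with $n_X=n_Z=n\ge3$. For an invertible matrix $L$ there is a permutation $\sigma$ with all $L_{i\sigma(i)}\ne0$, and then $(x\cdot Lz)^2$ contains every $x_i^2z_{\sigma(i)}^2$. Hence $\delta_{mod}=2/n$, and the conjectured rate is $n/4$. But if we pair $T_\lambda$ with fixed bump functions near a smooth point of $\{x\cdot z=0\}$ at which $a\neq0$, stationary phase gives $\|T_\lambda\|\ge c\lambda^{-1/2}$.

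\section{Phases in characteristic $p$}

\subsection{The truncated exponential}

In any polynomial ring, $\fm$ denotes the ideal generated by the variables. Let $\F$ be a finite field of characteristic $p$, and put
\[
\cA_n=\F[y_1,\dots,y_n]/(y_1^p,\dots,y_n^p),\qquad \exp_p(t)=\sum_{l=0}^{p-1}\frac{t^l}{l!}.
\]
The derivatives $\partial_i$ act on $\cA_n$, and their common kernel is $\F$. When working over $\F$ we treat $\lambda$ as an indeterminate. For $f=\sum c_\mu y^\mu\in\fm^2$, define
\begin{equation}\label{E}
\cE(f)=\prod_\mu\exp_p(\lambda c_\mu y^\mu)=\sum_{l\ge0}\lambda^l\cE_l(f)\in\cA_n[\lambda],\qquad \nu(f)=\deg_\lambda\cE(f).
\end{equation}

\begin{lemma}\label{basic}
Let $f,g\in\fm^2$.
\begin{enumerate}[(a)]
\item $\cE(f)$ is the only element of $\cA_n[\lambda]$ which equals $1$ at $y=0$ and satisfies $\partial_i\cE=\lambda(\partial_if)\cE$ for all $i$. In particular, $\partial_i\cE_{l+1}=(\partial_if)\cE_l$.
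\item $\cE(f+g)=\cE(f)\cE(g)$, and $\cE(f\circ L)=\cE(f)\circ L$ for every linear map $L:\F^{n'}\to\F^n$.
\item $\cE_l(f)\ne0$ for $0\le l\le\nu(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a single monomial, the two sides of the equation in (a) differ by a multiple of $y^{(p-1)\mu}\partial_iy^\mu$. This is zero in $\cA_n$ because $|\mu|\ge2$. The product rule gives the equation in general. Since $\cE(f)-1$ is nilpotent, $\cE(f)$ is a unit. The quotient of any other solution by $\cE(f)$ is killed by all $\partial_i$, so it equals $1$.

A linear substitution induces a homomorphism $\cA_n\to\cA_{n'}$, and (b) follows from the uniqueness in (a). For (c), if $\cE_l=0$, then $\cE_{l+1}$ is constant by (a). It vanishes at the origin, so it is zero.
\end{proof}

Now suppose that finitely many complex polynomials are given. A \emph{reduction} is a homomorphism $R\to\F$, where $R\subset\C$ is a finitely generated ring containing their coefficients and $\F$ is a finite field. We denote a polynomial and its reduction by the same letter. A statement holds \emph{for almost all reductions} if, for some $R$, it holds for all reductions $R\to\F$. We may always enlarge $R$. In particular, we may require $p$ to be large, and finitely many nonzero numbers to remain nonzero. Every such $R$ has reductions, because its quotients by maximal ideals are finite fields.

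For a complex polynomial $f\in\fm^2$, put
\[
\vartheta(f)=\sup\{\gamma:\ \nu(f)\ge\gamma p\text{ for almost all reductions}\}.
\]
This is a variant of the $F$-pure threshold \cite{fedder,tw}. Unlike that threshold it can exceed $1$, because $\cE_l(f)$ takes the place of $f^l/l!$ for $l\ge p$. By (\ref{E}) and Lemma \ref{basic}(b),
\begin{equation}\label{restrict}
\vartheta(cf)=\vartheta(f)\quad(c\ne0),\qquad \vartheta(f\circ L)\le\vartheta(f)\quad(L\text{ linear}),
\end{equation}
with equality in the second relation if $L$ is invertible.

\subsection{Nondegenerate polynomials}

The next proof adapts a differentiation argument familiar from the study of $F$-pure thresholds; see \cite{bs}.

\begin{proposition}\label{nondeg}
Let $g\in\fm^2\subset\C[y_1,\dots,y_N]$ be nonzero.
\begin{enumerate}[(a)]
\item Suppose that the exponents of $g$ lie in a hyperplane $w\cdot\mu=1$, and that their convex hull $F$ contains a point with all coordinates at most $\delta$. If $g$ is nondegenerate, then $\vartheta(g)\ge1/\delta$.
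\item If $g$ is homogeneous of degree $m$ and its critical set has codimension $q$, then $\vartheta(g)\ge q/m$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $A$ be the set of exponents of $g$, and let $\Gamma\ni0$ be the semigroup it generates. Grade the ring $\C[\Gamma]\subset\C[y]$ by $\deg y^\mu=w\cdot\mu$. It is generated in degree one and contains the polynomials $g_i=y_i\partial_ig$.

The points of the affine toric variety of $\C[\Gamma]$, other than its vertex, are obtained as follows \cite[Ch.~5, \S1]{gkz}. One chooses a face $F'$ of $F$, evaluates the monomials $y^\mu$ with $\mu\in A\cap F'$ at a point of $(\C\setminus0)^N$, and sets those with $\mu\in A\setminus F'$ equal to zero. By nondegeneracy, the $g_i$ have no common zero at such a point. The Nullstellensatz then gives an $l_0$ such that every monomial of degree $l_0$ in $\C[\Gamma]$ belongs to $\sum g_i\C[\Gamma]$. These finitely many identities persist in almost all reductions. There, every monomial of degree at least $l_0$ in $\F[\Gamma]$ belongs to $\sum g_i\F[\Gamma]$.

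Write the given point of $F$ as a convex combination $\sum_{\mu\in A}\theta_\mu\mu$, and put
\[
e=\sum_{\mu\in A}\bigl\lfloor(p-1)\theta_\mu/\delta\bigr\rfloor\,\mu\in\Gamma.
\]
All coordinates of $e$ are at most $p-1$, and $w\cdot e\ge(p-1)/\delta-|A|$. Let $l$ be the largest integer such that $\cE_l(g)$ contains a monomial $y^\mu$ with $e-\mu\in\Gamma$. It exists because $\cE_0=1$. By (\ref{E}), $w\cdot\mu=l$.

For $h\in\F[\Gamma]$, let $\Lambda(h)$ be the coefficient of $y^e$ in $h\,\cE_l$. Since $hg_i\cE_l=h\,y_i\partial_i\cE_{l+1}$, the maximality of $l$ gives $\Lambda(hg_i)=0$. But $\Lambda(y^{e-\mu})\ne0$, so $y^{e-\mu}$ has degree less than $l_0$. Therefore
\[
\nu(g)\ge l>(p-1)/\delta-|A|-l_0,
\]
which proves (a).

(b) A generic linear subspace of dimension $q$ meets the critical set only at the origin. By Bertini's theorem, the restriction of $g$ to it has an isolated critical point. By (\ref{restrict}), we may thus assume that $N=q$. Then the $\partial_ig$ generate an ideal containing some $\fm^{l_0}$, and this persists in almost all reductions. By Lemma \ref{basic}(a), $\fm^{l_0}$ annihilates $\cE_{\nu(g)}(g)$, which is a nonzero element of $\cA_q$, homogeneous of degree $m\nu(g)$. Some monomial multiple of this element is a nonzero multiple of $(y_1\cdots y_q)^{p-1}$. Hence $m\nu(g)>q(p-1)-l_0$.
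\end{proof}

\subsection{The twisted trace}

The following proposition is the central step of the proof.

\begin{proposition}\label{trace}
Let $w\in(0,\infty)^N$, and let $P$ be a polynomial whose exponents are mixed and satisfy $w\cdot\mu=1$. Then the phases (\ref{cycle}) satisfy
\[
\vartheta(\Phi_k)\ge(k-2)\,\vartheta(P^\sharp),\qquad k\ge3.
\]
\end{proposition}

\begin{proof}
Put $g(x,z)=P(x,z)-P(x,Jz)$. By (\ref{twisted}) and (\ref{restrict}), $\vartheta(g)=\vartheta(P^\sharp)$. Take any reduction of a ring containing the coefficients of $P$ and the entries of $J^{\pm1}$ and $(J')^{\pm1}$. The identity $P(J'x,Jz)=P(x,z)$ remains true over $\F$. We show that $\nu(\Phi_k)\ge(k-2)\nu(g)$.

Choose a monomial $x^\alpha z^\beta$ occurring in $\cE_{\nu(g)}(g)$. Then $w\cdot(\alpha,\beta)=\nu(g)$. Put $\alpha^*=(p-1)\one-\alpha$ and $\beta^*=(p-1)\one-\beta$. Let $\tau_x$ denote the operation of taking the coefficient of $(x_1\cdots x_{n_X})^{p-1}$, and define $\tau_z$ likewise. These operations play the part of integration. An invertible diagonal change of the variables multiplies them by nonzero constants.

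Let $V=\cA_{n_Z}\otimes_\F\F(\lambda)$, a finite dimensional vector space over $\F(\lambda)$. A kernel $K(z,z')\in\cA_{2n_Z}[\lambda]$ defines the operator $\phi\mapsto\tau_{z'}[K(z,z')\phi(z')]$ on $V$. Its trace is $\tau_z[K(z,z)]$, as one sees by taking $K$ to be a monomial. Let $\mathsf B$ be the operator with kernel
\[
B(z,z')=z^{\beta^*}\,\tau_x\Bigl[x^{\alpha^*}\cE\bigl(P(x,z)-P(x,z')\bigr)\Bigr],
\]
and let $\mathsf J\phi(z)=\phi(J^{-1}z)$. Below, $c_1,c_2,c_3$ denote nonzero elements of $\F$.

The operator $\mathsf{BJ}$ has kernel $c_1B(z,Jz')$. By Lemma \ref{basic}(b) and the choice of $(\alpha,\beta)$,
\[
\tr(\mathsf{BJ})=c_1\,\tau_z\tau_x\bigl[x^{\alpha^*}z^{\beta^*}\cE(g)\bigr]\ne0.
\]
Hence $\mathsf{BJ}$ is not nilpotent. Next, the substitution $x\mapsto J'x$ and the invariance of $P$ give $B(Jz,Jz')=c_2B(z,z')$. It follows that $\mathsf{BJ}=c_3\mathsf{JB}$. So $(\mathsf{BJ})^{k-1}$ is a scalar multiple of $\mathsf B^{k-1}\mathsf J^{k-1}$, and therefore
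\[
\mathsf B^{k-1}\ne0 .
\]

Since $P(0,z)=0$, the restriction of $\Phi_k$ to $\{x^k=0\}$ is
\[
\Psi=\sum_{i=1}^{k-1}\bigl[P(x^i,z^i)-P(x^i,z^{i+1})\bigr].
\]
By Lemma \ref{basic}(b), the kernel of $\mathsf B^{k-1}$, in the variables $(z^1,z^k)$, is
\[
\tau_{x^1}\cdots\tau_{x^{k-1}}\,\tau_{z^2}\cdots\tau_{z^{k-1}}
\Bigl[\cE(\Psi)\prod_{i=1}^{k-1}(x^i)^{\alpha^*}(z^i)^{\beta^*}\Bigr].
\]
As this is nonzero, some $\cE_l(\Psi)$ contains a monomial divisible by $\prod_{i=2}^{k-1}(x^i)^\alpha(z^i)^\beta$. Give each copy $(x^i,z^i)$ of the variables the weights $w$. Every monomial of $\cE_l(\Psi)$ then has weight $l$, so $l\ge(k-2)\nu(g)$. Finally, $\nu(\Phi_k)\ge\nu(\Psi)\ge l$.
\end{proof}

\section{Reduction to scalar integrals}

\subsection{Notation and the scalar estimate}

The link between $\vartheta$ and real oscillatory integrals is the following result, proved in \S6. The loss of $1$ in the exponent will disappear when we take $2k$th roots.

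\begin{proposition}\label{scalar}
Let $f\in\fm^2$ be a real polynomial in any number of variables, and let $\gamma<\vartheta(f)-1$. There is a neighborhood of the origin such that, for every smooth $a$ with compact support in it,
\[
\int e^{i\lambda f(y)}a(y)\,dy=O(\lambda^{-\gamma}),\qquad\lambda\to\infty.
\]
\end{proposition}

Write $Q_\rho=(-\rho,\rho)^N$, where $\rho<1$. Let $\chi(x,z)=\chi_1(x)\chi_2(z)$ be a real cutoff function which is supported in $Q_{2\rho}$ and equals $1$ on $Q_\rho$. For every real phase $S$ and every $a\in C_0^\infty(Q_\rho)$,
\begin{equation}\label{fourier}
\|T_\lambda[S,a]\|\le C_N\|a\|_{C^{N+1}}\|T_\lambda[S,\chi]\|.
\end{equation}
To see this, write $a$ as $\chi$ times its Fourier series on $[-\pi,\pi]^N$. Each exponential is a product of unimodular functions of $x$ and of $z$.

\subsection{A uniform operator estimate}

\begin{proposition}\label{uniform}
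Let $P$ be a real polynomial as in Proposition \ref{trace}, and let $0<r<\vartheta(P^\sharp)/2$. There are positive constants $M,\rho,\eta,C$ such that
\[
\|T_\lambda[\widetilde S,a]\|\le C\|a\|_{C^{N+1}}\lambda^{-r},\qquad\lambda>0,
\]
for all $a\in C_0^\infty(Q_\rho)$ and all smooth real $\widetilde S$ with $\|\widetilde S-P\|_{C^M(Q_\rho)}\le\eta$.
\end{proposition}

\begin{proof}
We may assume $\lambda\ge1$. Choose $\epsilon>0$ so that $\gamma=2r+4\epsilon<\vartheta(P^\sharp)$. Then choose an integer $M\ge N+1$ with $(2N+1)/M\le\epsilon$. Let $d$ be the number of mixed exponents with $|\mu|<M$, and put
\[
P_b=P+\sum_{\mu\text{ mixed},\ |\mu|<M}b_\mu y^\mu,\qquad b\in\R^d.
\]
Finally choose $k\ge3$ with $(d+1+2\gamma)/(2k)\le\epsilon$.

We first treat the phases $P_b$. Regard
\[
f=\sum_{i=1}^k\bigl[P_b(x^i,z^i)-P_b(x^i,z^{i+1})\bigr],\qquad z^{k+1}=z^1,
\]
as a polynomial in all the variables $b,x^i,z^i$. It lies in $\fm^2$ and restricts to $\Phi_k$ on $\{b=0\}$. By (\ref{restrict}) and Proposition \ref{trace}, $\vartheta(f)>(k-2)\gamma$. For $T_b=T_\lambda[P_b,\chi]$ we have
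\[
\|T_b\|^{2k}\le\tr(T_b^*T_b)^k=\int e^{i\lambda f}\prod_{l=1}^k\chi(x^l,z^l)^2\,dx^l\,dz^l.
\]
Integrate this inequality against a nonnegative cutoff function of $b$ and apply Proposition \ref{scalar}. If $\rho$ is small enough, we obtain
\begin{equation}\label{average}
\int_{|b|\le2\rho}\|T_b\|^{2k}\,db\le C\lambda^{1-(k-2)\gamma}.
\end{equation}

Let $|b_0|\le\rho$ and $|b-b_0|\le\rho/\lambda$. Then $T_\lambda[P_{b_0},a]=T_\lambda[P_b,ae^{i\lambda(P_{b_0}-P_b)}]$, and the exponential factor is bounded in $C^{N+1}(Q_\rho)$. By (\ref{fourier}), $\|T_\lambda[P_{b_0},a]\|\le C\|a\|_{C^{N+1}}\|T_b\|$. These $b$ fill a ball of measure $c\lambda^{-d}$, so (\ref{average}) gives
\begin{equation}\label{poly}
\|T_\lambda[P_{b_0},a]\|\le C\|a\|_{C^{N+1}}\lambda^{\frac{d+1-(k-2)\gamma}{2k}}\le C\|a\|_{C^{N+1}}\lambda^{-r-\epsilon},\qquad|b_0|\le\rho.
\end{equation}

Now let $\widetilde S$ be as in the statement, with $\eta\le1$. Take a standard partition of unity on $Q_\rho$ by $O(\lambda^{N/M})$ functions $\psi$ adapted to cubes of side $\lambda^{-1/M}$. For each $\psi$ with $a\psi\not\equiv0$, write $\widetilde S-P=G+G'$, where $G$ is the Taylor polynomial of degree $M-1$ at a point of the support of $a\psi$. The coefficients of $G$ are $O(\eta)$. So if $\eta$ is small, $P+G$ differs only by pure terms from some $P_{b_0}$ with $|b_0|\le\rho$.

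On the support of $a\psi$ we have $|\lambda\partial^\mu G'|\le C\lambda^{|\mu|/M}$ for $|\mu|\le M$. Hence
\[
\|a\psi e^{i\lambda G'}\|_{C^{N+1}}\le C\|a\|_{C^{N+1}}\lambda^{(N+1)/M}.
\]
Apply (\ref{poly}) with this amplitude and sum over $\psi$. The total loss is $\lambda^{(2N+1)/M}\le\lambda^\epsilon$, which proves the proposition.
\end{proof}

\subsection{Proofs of the decay estimates}

For $w\in(0,\infty)^N$ and $t>0$, let $D_ty=(t^{w_1}y_1,\dots,t^{w_N}y_N)$ and $S^{(t)}=t^{-1}S\circ D_t$. A change of variables gives
\begin{equation}\label{scale}
\|T_\lambda[S,a]\|=t^{(w_1+\dots+w_N)/2}\,\|T_{t\lambda}[S^{(t)},a\circ D_t]\|.
\end{equation}

\begin{proof}[{\bf Proof of Theorem \ref{thm1}}]
Subtracting the same pure function from $S$ and $\widetilde S$, we may assume (\ref{normal}). Let $P=S_F$. Its exponents are mixed, so $P^\sharp$ has the same exponents as $P$. Proposition \ref{nondeg}(a) gives $\vartheta(P^\sharp)\ge1/\delta$. We may assume $\epsilon<1/(2\delta)$, and we take $M$ and $\rho$ from Proposition \ref{uniform} with $r=1/(2\delta)-\epsilon$.

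Every Taylor term of $S-P$ has weight greater than $1$. By Taylor's formula, $S^{(t)}\to P$ in $C^M(Q_\rho)$ as $t\to0$. Fix a small $t$ and put $U=D_tQ_\rho$. If $\widetilde S$ is close enough to $S$ in $C^M(U)$, then Proposition \ref{uniform} applies to $\widetilde S^{(t)}$, and (\ref{scale}) gives (\ref{mainest}). Together with Proposition \ref{lower}, this shows that $r(S)=1/(2\delta)$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm3}}]
Take $P=S$ and $w=\frac1m\one$. Propositions \ref{nondeg}(b) and \ref{uniform} give the estimate for amplitudes of small support, and (\ref{scale}) extends it to all amplitudes. The last assertion follows from Proposition \ref{lower}, since $\delta(S)\ge m/N$.
\end{proof}

\section{Proof of Proposition \ref{scalar}}

Rename the given polynomial $f_0(y_3,\dots,y_n)$. We may assume $\gamma>0$. Choose an integer $j\ge1$ with $\gamma<j<\vartheta(f_0)$, and put
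\[
f=y_1y_2+f_0(y_3,\dots,y_n).
\]
Since $f_0\neq0$, the polynomial $f$ is irreducible. Since $\cE(f)=\exp_p(\lambda y_1y_2)\cE(f_0)$,
\begin{equation}\label{nubig}
\nu(f)\ge(j+1)p-1\qquad\text{for almost all reductions}.
\end{equation}
We shall deduce that the $j$th Hodge ideal of $f$ is trivial at the origin, and from this the decay of the integral.

The case $j=0$ of the first deduction is the theorem that $F$-pure pairs are log canonical \cite{hw}. Criteria in characteristic $p$ for higher Du Bois and higher rational singularities were found by Kawakami and Witaszek \cite{kw1,kw2}, and the polynomial $\Delta$ below appears in the Fedder-type criteria of \cite{kty}. We give a direct proof of the statement we need. It uses differences of local liftings of Frobenius, an idea taken from Deligne and Illusie \cite{di}.

\subsection{Hodge ideals}

Let $X=\C^n$ and $D=\{f=0\}$. Let $\pi:Y\to X$ be a projective log resolution of $D$ which is an isomorphism over the complement of the singular set of $D$, and let $E$ be the reduced inverse image of $D$. All sheaves are algebraic, and we write $f$ also for $f\circ\pi$. Let $\mathcal D^{l}$ be the sheaf of differential operators of order at most $l$ on $X$. For $l\ge0$, the de Rham differential makes
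\[
A_l^{-i}=\Omega_Y^{n-i}(\log E)\otimes\pi^*\mathcal D^{l-i},\qquad 0\le i\le n,
\]
into a complex $A_l^\bullet$. We use the following facts, which rest on Saito's theory of Hodge modules. For (a) and (b) see \cite[\S\S9, 12]{mp1}, and for (c) see \cite{saito} or \cite[Cor.~C]{mp2}. Since $X$ is affine, we state them in terms of hypercohomology.

\begin{theoremc}[Saito; Musta\c t\u a and Popa]
Let $l\ge0$.
\begin{enumerate}[(a)]
\item There is a natural map from $\HH^0(Y,A_l^\bullet)$ to the rational $n$-forms on $X$. Where $\pi$ is an isomorphism, it is induced by $g\,dy\otimes\partial^\mu\mapsto((-\partial)^\mu g)\,dy$. Its image is $I_l\,f^{-l-1}dy$ for an ideal $I_l\subset\C[y]$, the $l$th Hodge ideal.
\item $\HH^i(Y,A_l^\bullet)=0$ for $i>0$.
\item If $I_l\not\subset\fm$, then the Bernstein--Sato polynomial of $f$ at the origin is $(s+1)\tilde b(s)$, where all roots of $\tilde b$ are real and at most $-l-1$.
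\end{enumerate}
\end{theoremc}

Let $\cT$ be the bundle of logarithmic vector fields on $Y$, dual to $\Omega^1_Y(\log E)$, and let $\omega_Y$ be the bundle of $n$-forms. Let $\mathcal S^l$ be the sheaf of forms of degree $l$ in indeterminates $\xi_1,\dots,\xi_n$, with coefficients in $\cO_Y$. Define $\pi':\cT\to\mathcal S^1$ by $\pi'(v)=\sum_l v(y_l)\xi_l$. Consider the Koszul complex $L^{-i}=\mathcal S^{j-i}\otimes\Lambda^i\cT$, with differential
\[
\partial(G\otimes v_1\wedge\dots\wedge v_i)=\sum_{l=1}^i(-1)^{l-1}\pi'(v_l)\,G\otimes v_1\wedge\dots\wedge\widehat{v_l}\wedge\dots\wedge v_i .
\]
Since $\Omega_Y^{n-i}(\log E)\cong\omega_Y(E)\otimes\Lambda^i\cT$, passing to principal symbols gives
\[
K^\bullet:=A_j^\bullet/A_{j-1}^\bullet\cong\omega_Y(E)\otimes L^\bullet .
\]

Over $\{y_2\ne0\}$ the hypersurface $D$ is smooth and $\pi$ is an isomorphism. Call the corresponding affine open subset $Y_0\subset Y$. On $Y_0$, a class in $\HH^0(Y,K^\bullet)$ is represented by a section $f^{-1}dy\otimes G(y,\xi)$ of $K^0$. Substituting $\xi=\nabla f$ in $G$ defines a $\C[y]$-linear map
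\[
\ev:\HH^0(Y,K^\bullet)\longrightarrow\cO(Y_0)/(f).
\]
It is well defined because the substitution takes $\pi'(v)$ to $v(f)$, which is a multiple of $f$ when $v$ is logarithmic.

\begin{lemma}\label{char0}
Every element of the image of $\ev$ is the class of a polynomial in $I_j$.
\end{lemma}

\begin{proof}
Since $\HH^1(Y,A_{j-1}^\bullet)=0$, a class in $\HH^0(Y,K^\bullet)$ lifts to $\HH^0(Y,A_j^\bullet)$. Represent the lift on $Y_0$ by $\sum_{|\mu|\le j}g_\mu f^{-1}dy\otimes\partial^\mu$. By Theorem C(a), $\sum(-\partial)^\mu(g_\mu/f)=g/f^{j+1}$ for some $g\in I_j$. Comparing the poles of order $j+1$, we find $g\equiv j!\sum_{|\mu|=j}g_\mu(\nabla f)^\mu$ modulo $f$.
\end{proof}

\subsection{A cocycle in characteristic $p$}

Cover $Y$ by finitely many affine open sets $Y_\alpha$, each with \'etale coordinates $t_1,\dots,t_n$ such that every component of $E$ meeting $Y_\alpha$ is defined there by one coordinate. Then $f$ is a unit times a monomial in these defining coordinates. We include $Y_0$ in the cover, with coordinates $(f,y_2,\dots,y_n)$.

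All of these data are defined over a finitely generated ring $R\subset\C$. After enlarging $R$, the model of $Y$ is smooth over $R$ and projective over $\mathbb A^n_R$, and the charts have the properties just listed. The complex $K^\bullet$ and the map $\ev$ are then defined over $R$ too.

The total \v Cech complex of $K^\bullet$ is a bounded complex of flat $R$-modules. Its cohomology modules are finitely generated over $R[y]$, because $\pi$ is projective. By generic freeness, they become free over $R$ after one nonzero element of $R$ is inverted. From then on,
\begin{equation}\label{base}
\text{the formation of $\HH^0(Y,K^\bullet)$ commutes with every base change $R\to R'$.}
\end{equation}
By inverting a further element we may assume that $R$ is smooth over $\Z$. Every reduction $R\to\F$ then lifts to a homomorphism from $R$ to the ring $W$ of Witt vectors of length two over $\F$. We also assume that $p$ exceeds $n$ and all multiplicities of $f$ along the components of $E$, and that (\ref{nubig}) holds.

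Fix such a reduction and such a lift. In the next two lemmas $X$, $Y$, $f$ and $K^\bullet$ are taken over $\F$, and a tilde marks the corresponding objects over $W$. Let $\sigma$ be the Frobenius automorphism of $W$, and let $\varphi$ be the $\sigma$-linear endomorphism of $W[y]$ with $\varphi(y_l)=y_l^p$. Define $\Delta\in\F[y]$ by
\[
\tilde f^{\,p}-\varphi(\tilde f)=p\,\Delta .
\]

\begin{lemma}\label{fedder}
$f^{p-1}\Delta^j\ne0$ in $\cA_n$.
\end{lemma}

\begin{proof}
Differentiating the definition gives $\partial_i\Delta=f^{p-1}\partial_if-y_i^{p-1}(\partial_if)^p$. In $\cA_n$ we have $(\partial_if)^p=0$ and $f^p=0$. Using $(p-1)!=-1$, we obtain
\[
\partial_i\exp_p(\lambda f)=\lambda(\partial_if)\exp_p(\lambda f)+\lambda^pf^{p-1}\partial_if
=(\lambda\,\partial_if+\lambda^p\partial_i\Delta)\exp_p(\lambda f).
\]
Since $\Delta\in\fm^{2p}$ and $p>n$, we also have $\Delta^{p-1}=0$ in $\cA_n$. So $\exp_p(-\lambda^p\Delta)$ is differentiated like an ordinary exponential. By Lemma \ref{basic}(a),
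\[
\cE(f)=\exp_p(\lambda f)\exp_p(-\lambda^p\Delta).
\]
Thus $\cE_{jp+p-1}(f)$ is a multiple of $f^{p-1}\Delta^j$. It is nonzero by (\ref{nubig}) and Lemma \ref{basic}(c).
\end{proof}

\begin{lemma}\label{charp}
Over $\F$, the image of $\ev$ contains the class of a polynomial $u$ with $u(0)\ne0$.
\end{lemma}

\begin{proof}
\emph{Step 1: liftings of Frobenius.} Since the coordinates are \'etale, the structure sheaf of $\widetilde Y_\alpha$ has a unique $\sigma$-linear endomorphism $\varphi_\alpha$ which lifts the $p$th power map and satisfies $\varphi_\alpha(t_l)=t_l^p$. Put
\[
h_\alpha=\frac{\varphi_\alpha\pi^*-\pi^*\varphi}p,\qquad\kappa_{\alpha\beta}=\frac{\varphi_\beta-\varphi_\alpha}p .
\]
These are additive maps, from $\F[y]$ to $\cO(Y_\alpha)$ and from $\cO(Y_\alpha\cap Y_\beta)$ to itself, respectively. They vanish on constants and obey the rule $h(gg')=g^ph(g')+g'^ph(g)$. In particular, $h_\alpha(g)=\sum_l(\partial_lg)^ph_\alpha(y_l)$.

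Let $\Fr$ be the absolute Frobenius morphism of $Y$. We identify $h_\alpha$ with the section $\sum_lh_\alpha(y_l)\Fr^*\xi_l$ of $\Fr^*\mathcal S^1$, and $\kappa_{\alpha\beta}$ with $\sum_l\kappa_{\alpha\beta}(t_l)\Fr^*(\partial/\partial t_l)$.

Suppose that a coordinate $t$ of $\widetilde Y_\alpha$ defines a component of $\widetilde E$. On the overlap with $\widetilde Y_\beta$, it is either a unit, or a unit times a coordinate of $\widetilde Y_\beta$. In both cases $\varphi_\beta(t)\in t^p(1+p\,\cO)$, so $t^p$ divides $\kappa_{\alpha\beta}(t)$. Hence $\kappa_{\alpha\beta}$ is a section of $\Fr^*\cT$. The definitions give
\begin{equation}\label{hk}
\kappa_{\alpha\beta}+\kappa_{\beta\beta'}=\kappa_{\alpha\beta'},\qquad(\Fr^*\pi')(\kappa_{\alpha\beta})=h_\beta-h_\alpha,\qquad h_0(f)=\Delta .
\end{equation}
The last identity holds because $f$ is a coordinate on $Y_0$.

\emph{Step 2: a cocycle of $\Fr^*L^\bullet$.} Let $H_l$ denote the complete symmetric polynomial of degree $l$, with $H_l=0$ for $l<0$. For a tuple $I=(\alpha_0,\dots,\alpha_i)$, write
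\[
H_l(I)=H_l(h_{\alpha_0},\dots,h_{\alpha_i}),\qquad
\kappa_I=\kappa_{\alpha_0\alpha_1}\wedge\dots\wedge\kappa_{\alpha_0\alpha_i},
\]
where $\kappa_I=1$ if $i=0$. Define a \v Cech $i$-cochain with values in $\Fr^*L^{-i}$ by
\[
c^i_I=H_{j-i}(I)\otimes\kappa_I .
\]
Let $i\ge1$, and let $I_l$ be $I$ with $\alpha_l$ omitted. Expanding $\kappa_{I_0}$ by the first identity in (\ref{hk}) gives $\sum_{l=0}^i(-1)^l\kappa_{I_l}=0$. Moreover,
\[
H_{j-i+1}(I_l)=H_{j-i+1}(I)-h_{\alpha_l}H_{j-i}(I).
\]
Therefore
\begin{align*}
\sum_{l=0}^i(-1)^lc^{i-1}_{I_l}&=-H_{j-i}(I)\sum_{l=0}^i(-1)^lh_{\alpha_l}\otimes\kappa_{I_l}\\
&=H_{j-i}(I)\sum_{l=1}^i(-1)^{l-1}(h_{\alpha_l}-h_{\alpha_0})\otimes\kappa_{I_l}=(\Fr^*\partial)\,c^i_I .
\end{align*}
So, with suitable signs, the $c^i$ form a cocycle of total degree zero in the \v Cech complex of $\Fr^*L^\bullet$. Its component on $Y_0$ is $c^0_0=h_0^j$.

\emph{Step 3: the Cartier operator.} Let $\mathcal C$ be the Cartier operator on rational $n$-forms. It depends only on the function field, is additive, and satisfies $\mathcal C(g^p\omega)=g\,\mathcal C(\omega)$. In any \'etale coordinates, $\mathcal C(t^\mu dt)=dt$ for $\mu=(p-1)\one$, and $\mathcal C(t^\mu dt)=0$ for the other $\mu\in\{0,\dots,p-1\}^n$. It preserves regular forms, and hence maps $\omega_Y(pE)$ into $\omega_Y(E)$.

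By Lemma \ref{fedder}, there is a monomial $y^\mu$ such that $(y_1\cdots y_n)^{p-1}$ occurs in $y^\mu f^{p-1}\Delta^j$. By our choice of $p$, the form $\omega=\pi^*(y^\mu dy/f)$ is a global section of $\omega_Y(pE)$. For any vector bundle $\mathcal V$ on $Y$, the rule
\[
g\,\Fr^*v\longmapsto\mathcal C(g\omega)\otimes v
\]
defines an additive map of sheaves $\Fr^*\mathcal V\to\omega_Y(E)\otimes\mathcal V$, which is natural in $\mathcal V$. It therefore carries the cocycle of Step 2 to a cocycle of $K^\bullet$.

Let us compute $\ev$ of its class. Write $h_0^j=\sum_{|e|=j}g_e\Fr^*\xi^e$. Substituting $\xi=\nabla f$ in the component on $Y_0$ gives
\[
\sum_e(\nabla f)^e\,\mathcal C(g_e\omega)=\mathcal C\bigl(h_0(f)^j\omega\bigr)=\mathcal C(\Delta^j\omega)
=f^{-1}\,\mathcal C\bigl(y^\mu f^{p-1}\Delta^jdy\bigr).
\]
The last expression is $uf^{-1}dy$ for a polynomial $u$, and $u(0)\ne0$ by the choice of $\mu$.
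\end{proof}

\begin{lemma}\label{trivial}
$I_j\not\subset\fm$.
\end{lemma}

\begin{proof}
Suppose that $I_j\subset\fm$. Choose finitely many generators of the $R[y]$-module $\HH^0(Y,K^\bullet)$ over $R$. By Lemma \ref{char0}, their images under $\ev$ are congruent modulo $f$ to complex polynomials vanishing at the origin. Enlarge $R$ so that these polynomials and congruences are defined over it, and so that $f_0$ remains nonzero in every reduction. Invert one more element to keep $R$ smooth over $\Z$.

By (\ref{base}), the same classes generate $\HH^0(Y,K^\bullet)$ after reduction to $\F$. Hence the polynomial $u$ of Lemma \ref{charp} is congruent to some $u'\in\fm$ modulo $f\,\F[y,y_2^{-1}]$. Since $y_2$ does not divide $f$, it follows that $f$ divides $u-u'$ in $\F[y]$. Then $u(0)=0$, a contradiction.
\end{proof}

\subsection{Decay of the real integral}

The remaining argument is classical. By Lemma \ref{trivial} and Theorem C(c), there is a differential operator $\mathcal P(s)$, polynomial in $s$ and with coefficients regular near the origin, such that
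\[
\mathcal P(s)f^{s+1}=(s+1)\tilde b(s)f^s,\qquad \tilde b(s)\ne0\ \text{ for }\operatorname{Re}s>-j-1.
\]
Setting $s=-1$ shows that $\mathcal P(-1)1=0$. On a small real neighborhood of the origin, consider the distributions
\[
Z(s)=\lim_{t\downarrow0}(t-if)^s=e^{-i\pi s/2}f_+^s+e^{i\pi s/2}f_-^s .
\]
For some $\epsilon_0>0$ they are integrable functions, holomorphic in $\operatorname{Re}s>-\epsilon_0$, and $Z(0)=1$. For $\operatorname{Re}s$ large,
\[
Z(s)=\frac{i\,\mathcal P(s)Z(s+1)}{(s+1)\tilde b(s)} .
\]
At $s=-1$ the numerator is $i\mathcal P(-1)1=0$. Repeated use of this identity therefore continues $Z$ holomorphically to $\operatorname{Re}s>-j-1$.

For $\phi\in C_0^\infty$ supported near the origin, $I(\lambda)=\int e^{i\lambda f}\phi\,dy$ has an asymptotic expansion in terms $\lambda^{-e}(\log\lambda)^l$. Here $0\le l<n$, and $e$ runs through finitely many arithmetic progressions of positive rational numbers \cite[Ch.~6]{agv}. Inserting a factor $\exp(-t\lambda)$ and letting $t\downarrow0$, we find that
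\[
\int_0^\infty I(\lambda)\lambda^{-s-1}\,d\lambda=\Gamma(-s)\langle Z(s),\phi\rangle
\]
when $\operatorname{Re}s$ is negative and close to zero. If the leading term of the expansion has exponent $e$, then the continuation of the left side has a pole at $s=-e$. The right side has no pole in $-j-1<\operatorname{Re}s<0$. Hence $e\ge j+1$, or the expansion vanishes. In either case $I(\lambda)=O(\lambda^{-\gamma-1})$.

Finally, take $\phi=\psi(y_1,y_2)\,a(y_3,\dots,y_n)$ with $\psi(0)=1$. By stationary phase,
\[
I(\lambda)=\Bigl(\frac{2\pi}\lambda+O(\lambda^{-2})\Bigr)\int e^{i\lambda f_0}a\,dy_3\cdots dy_n .
\]
The last integral is therefore $O(\lambda^{-\gamma})$. This proves Proposition \ref{scalar}, and completes the proofs of Theorems \ref{thm1}--\ref{thm3}. \qed

\begin{thebibliography}{99}

\bibitem{agv} V.I. Arnold, S.M. Gusein-Zade and A.N. Varchenko, \emph{Singularities of Differentiable Maps}, Vol.~II, Birkh\"auser, 1988.

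\bibitem{bs} B. Bhatt and A.K. Singh, \emph{The $F$-pure threshold of a Calabi--Yau hypersurface}, Math. Ann. {\bf 362} (2015), 551--567.

\bibitem{cly} C. Cho, J.B. Lee and C.W. Yang, \emph{Sharp $L^2$ estimates for $(2+1)$-dimensional oscillatory integral operators with homogeneous binomial phases}, arXiv:2608.08683.

\bibitem{di} P. Deligne and L. Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. {\bf 89} (1987), 247--270.

\bibitem{fedder} R. Fedder, \emph{$F$-purity and rational singularity}, Trans. Amer. Math. Soc. {\bf 278} (1983), 461--480.

\bibitem{gkz} I.M. Gelfand, M.M. Kapranov and A.V. Zelevinsky, \emph{Discriminants, Resultants, and Multidimensional Determinants}, Birkh\"auser, 1994.

\bibitem{ggx} M. Gilula, P.T. Gressman and L. Xiao, \emph{Higher decay inequalities for multilinear oscillatory integrals}, Math. Res. Lett. {\bf 25} (2018), 819--842.

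\bibitem{greenblatt} M. Greenblatt, \emph{Sharp $L^2$ estimates for one-dimensional oscillatory integral operators with $C^\infty$ phase}, Amer. J. Math. {\bf 127} (2005), 659--695.

\bibitem{gpt} A. Greenleaf, M. Pramanik and W. Tang, \emph{Oscillatory integral operators with homogeneous polynomial phases in several variables}, J. Funct. Anal. {\bf 244} (2007), 444--487; arXiv:math/0605102.

\bibitem{hw} N. Hara and K. Watanabe, \emph{$F$-regular and $F$-pure rings vs.\ log terminal and log canonical singularities}, J. Algebraic Geom. {\bf 11} (2002), 363--392.

\bibitem{hs} D. He and Z. Shi, \emph{Sharp bounds for oscillatory integral operators with homogeneous polynomial phases}, arXiv:1905.07980.

\bibitem{hor} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. {\bf 11} (1973), 1--11.

\bibitem{kty} T. Kawakami, T. Takamatsu and S. Yoshikawa, \emph{Fedder type criteria for quasi-$F$-splitting}, arXiv:2204.10076.

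\bibitem{kw1} T. Kawakami and J. Witaszek, \emph{Higher $F$-injective singularities}, arXiv:2412.08887.

\bibitem{kw2} \bysame, \emph{Higher $F$-rational singularities}, arXiv:2604.12362.

\bibitem{kou} A.G. Kouchnirenko, \emph{Poly\`edres de Newton et nombres de Milnor}, Invent. Math. {\bf 32} (1976), 1--31.

\bibitem{lt} J. Lang and W. Tang, \emph{Decay rates for $(2+1)$-dimensional oscillatory integral operators with homogeneous polynomial phases}, arXiv:2608.06178.

\bibitem{mp1} M. Musta\c t\u a and M. Popa, \emph{Hodge ideals}, Mem. Amer. Math. Soc. {\bf 262} (2019), no.~1268; arXiv:1605.08088.

\bibitem{mp2} \bysame, \emph{Hodge ideals for $\mathbb Q$-divisors, $V$-filtration, and minimal exponent}, Forum Math. Sigma {\bf 8} (2020), e19.

\bibitem{ps97} D.H. Phong and E.M. Stein, \emph{The Newton polyhedron and oscillatory integral operators}, Acta Math. {\bf 179} (1997), 105--152.

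\bibitem{pss} D.H. Phong, E.M. Stein and J. Sturm, \emph{Multilinear level set operators, oscillatory integral operators, and Newton polyhedra}, Math. Ann. {\bf 319} (2001), 573--596.

\bibitem{rychkov} V. Rychkov, \emph{Sharp $L^2$ bounds for oscillatory integral operators with $C^\infty$ phases}, Math. Z. {\bf 236} (2001), 461--489.

\bibitem{saito} M. Saito, \emph{Hodge ideals and microlocal $V$-filtration}, arXiv:1612.08667.

\bibitem{tw} S. Takagi and K. Watanabe, \emph{On $F$-pure thresholds}, J. Algebra {\bf 282} (2004), 278--297.

\bibitem{tang} W. Tang, \emph{Decay rates of oscillatory integral operators in $(1+2)$-dimensions}, Forum Math. {\bf 18} (2006), 427--444.

\bibitem{var} A. Varchenko, \emph{Newton polyhedra and estimates of oscillatory integrals}, Funct. Anal. Appl. {\bf 10} (1976), 175--196.

\bibitem{xu} S. Xu, \emph{Sharp decay estimates for $(2+1)$-dimensional oscillatory integral operators via Newton height}, arXiv:2607.16185.

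\bibitem{xy} S. Xu and D. Yan, \emph{The sharp $L^p$ decay of oscillatory integral operators with certain homogeneous polynomial phases in several variables}, arXiv:1708.01865.

\end{thebibliography}

\end{document}
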